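\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\pH}{{}^p\!H}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Jantzen filtrations of tensor products]{Baxter's variables and Jantzen filtrations of tensor products}
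\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Fujita and Hernandez on monoidal Jantzen filtrations for all untwisted quantum loop algebras. It was known in simply-laced types. More generally, we consider tensor products of arbitrary simple finite-dimensional representations, taken in any order. We show that the layers of their Jantzen filtrations are semisimple, with multiplicities given by the product of the quantum Grothendieck ring. This determines the zeros and poles of the $R$-matrix of any two simple representations. The proof combines a hard Lefschetz theorem for hyperbolic localization with a functor, written in Baxter's variables, which relates tensor products to convolution products for quiver Hecke algebras. We also obtain the conjecture of Fujita and Hernandez for symmetric quiver Hecke algebras and all reduced words.
\end{abstract}

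\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two simple finite-dimensional representations $V$ and $W$ of a quantum loop algebra $U_q(L\g)$ commute at a generic value of the spectral parameter. The isomorphism is the normalized $R$-matrix
$$
R(\zeta): V(\zeta)\otimes W\longrightarrow W\otimes V(\zeta),
$$
a rational function of $\zeta$. At $\zeta=1$ it may have zeros and poles, and their orders define a filtration of $V\otimes W$ by submodules. For the six-vertex model at its special point, the two layers are the triplet and the singlet.

Jantzen filtered Verma modules in the same way. By a theorem of Beilinson and Bernstein \cite{BB}, the layers of his filtration are semisimple and are described by Kazhdan--Lusztig polynomials. What describes the layers in the case of an $R$-matrix?

The natural candidate is the quantum Grothendieck ring $\cK_t$. This non-commutative deformation of the Grothendieck ring was constructed from quiver varieties in simply-laced types \cite{N,VV1}, and combinatorially in general \cite{H1}. It has a canonical basis, formed by the $(q,t)$-characters $\chi_{q,t}(L)$ of the simple representations. Neither construction says what $t$ measures inside a tensor product.

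Fujita and Hernandez \cite{FuH} proposed an answer. Using $R$-matrices, they defined a \emph{monoidal Jantzen filtration} on a product of fundamental representations taken in any order. Counting its layers with powers of $t$ deforms the multiplication of the Grothendieck ring. They conjectured that this multiplication is associative and that the resulting ring is $\cK_t$. They proved this for simply-laced $\g$ by means of quiver varieties, building on a note of Grojnowski \cite{G}. They also made the associativity conjecture for symmetric quiver Hecke algebras, and proved it for reduced words adapted to a quiver.

\smallskip

Here we prove their conjecture for every $\g$, and we remove the assumption that the factors are fundamental (Theorem \ref{main}). For two simple representations the result says that the layers $\Gr_k$ of $V\otimes W$ are semisimple and that
\begin{equation}\label{intro}
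\chi_{q,t}(V)*\chi_{q,t}(W)=t^{c}\sum_{k\in\Z}t^{-k}\chi_{q,t}(\Gr_k),
\end{equation}
for an explicit $c$. As far as we know, the conjecture was open in the non-simply-laced types, and the statement for arbitrary simple factors is new also in types $ADE$.

\smallskip

The proof has two ingredients.

\smallskip

The first is a hard Lefschetz theorem for convolution products of simple modules over a symmetric quiver Hecke algebra (Theorem \ref{HL}). The argument of \cite{G,FuH} requires an action of $\C^\times$ which contracts a slice to a point, so that the fundamental example of Bernstein and Lunts \cite{BL} applies. For general simple modules the relevant action has weights of both signs. We treat it by comparing the affine quotient with the two projective quotients over it, which are familiar from the theory of flips \cite{Th}.

The second ingredient carries this theorem over to $U_q(L\g)$. It is written in the variables used in the work of Frenkel and Hernandez on Baxter's relations \cite{FH}. They write each variable of the $q$-character as a ratio of two \emph{prefundamental} $\ell$-weights,
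$$
Y_{i,p}=\Psi_{i,p-d_i}/\Psi_{i,p+d_i},
$$
and show that in these variables the Cartan currents are governed by polynomial operators. We represent a factor $\Psi_{i,p}$ by a fixed red strand, and a root of a polynomial by a movable black strand. For $\g=sl_2$ the two-dimensional representation is one black strand confined between two red ones. Its two possible positions are the two terms of Baxter's $TQ$ relation. In general this gives a functor from modules over a quiver Hecke algebra, which is of symmetric type even when $\g$ is not. We prove that it takes deformed convolution products of simple modules to deformed tensor products (Theorem \ref{tensor}). The point is that the lattices agree, and not only their characters.

\medskip

Three comments on related work are in order.

\smallskip

(1) The functor itself is essentially known. It is a version of the equivalences of \cite{KTWWY} for truncated shifted Yangians and of Varagnolo and Vasserot \cite{VV3} in non-symmetric types, where the unfolded diagram comes from \cite{NW}. The link between truncations and the polynomiality of \cite{FH} is due to Hernandez \cite{H3}. It is pointed out in \cite{VV3} that the equivalence provides a grading and a monoidal structure; see also \cite{KLLPW}. We need explicit formulas to compare with the Drinfeld--Jimbo coproduct, so we construct the functor directly.

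(2) If $V$ or $W$ is real, the leading coefficient of $R(\zeta)$ has simple image \cite{KKKO1}, and $R$-matrices can be studied by cluster methods \cite{KKKO2,CFM}. Corollary \ref{poles} requires no reality assumption.

(3) At $t=1$, the conjecture of \cite{FuH} contains the Kazhdan--Lusztig type statement \cite[Conjecture 7.3]{H1}, for which see \cite{N,FHOO,FQ}. We do not assume it. A conjecture on a Jantzen-like filtration of standard modules, in the language of shuffle algebras, appears in \cite{Sh}. We do not compare that filtration with ours.

\medskip

Sections \ref{loop} and \ref{klr} contain background on quantum loop algebras and on quiver Hecke algebras. In Section \ref{jantzen} we state the main theorem and derive its applications. Section \ref{lefschetz} proves the hard Lefschetz theorem. The functor is constructed in Section \ref{functor} and compared with tensor products in Section \ref{products}. Section \ref{end} completes the proof.

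\section{Quantum loop algebra and its representations}\label{loop}

\subsection{Quantum loop algebra}
Let $\g$ be a simple Lie algebra with Cartan matrix $(c_{ij})_{i,j\in I}$, symmetrizers $d_i\in\{1,r^\vee\}$ and dual Coxeter number $h^\vee$. Fix $q\in\C^\times$, not a root of unity, and a square root of $q$. Put $q_i=q^{d_i}$. The algebra $U=U_q(L\g)$ has Drinfeld generators $x^\pm_{i,r}$, $h_{i,r}$, $k_i^{\pm1}$ and Cartan currents $\phi_i^\pm(z)$. We use the conventions of \cite{FH}; in particular $\Delta(e_i)=e_i\otimes1+k_i\otimes e_i$. Let $U^0$ be the subalgebra generated by the Cartan currents, and let $U_J$ be the subalgebra generated by the Drinfeld generators with $i\in J$. The twist of a module $V$ by $x^\pm_{i,r}\mapsto\zeta^rx^\pm_{i,r}$ is denoted by $V(\zeta)$.

If $V'$ is generated by a highest weight vector $v'$, then for any $V$
\begin{equation}\label{coprod}
x^+_{i,r}(v\otimes v')=(x^+_{i,r}v)\otimes v',\qquad V\otimes V'=U\,(V\otimes v').
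\end{equation}
The first equality follows from the coproduct formulas of \cite{Da} (see \cite[Section 2]{H2}). The second holds for a cyclic module over any Hopf algebra with invertible antipode.

Define the matrix $C(z)$ by $C_{ii}(z)=z^{d_i}+z^{-d_i}$ and $C_{ij}(z)=[c_{ij}]_z$ for $i\ne j$. Let $C_{ij}[k]$ be the coefficient of $z^k$ in $C_{ij}(z)$, and expand the entries of the inverse matrix as $\tilde C_{ij}(z)=\sum_{k>0}\tilde c_{ij}(k)z^k$. By \cite[Section 4]{FO},
\begin{equation}\label{inverse}
\tilde C_{ij}(z)+z^{r^\vee h^\vee}\tilde C_{i^*j}(z)=\sum_{0<k<r^\vee h^\vee}\tilde c_{ij}(k)z^k\in\Z_{\geq0}[z],
\end{equation}
where $i\mapsto i^*$ is the involution induced by the longest element of the Weyl group.

\subsection{Finite-dimensional representations}\label{fd}
We write $Y_{i,p}$ for the variable $Y_{i,q^p}$ of \cite{FR}, and $A_{i,p}=\prod_{j,k}Y_{j,p+k}^{C_{ji}[k]}$. Let $\cC$ be the category of finite-dimensional modules whose $\ell$-weights are Laurent monomials in the $Y_{i,p}$, $p\in\Z$. Its simple objects $L(m)$ are indexed by dominant monomials. We write $m'\le m$ if $m/m'$ is a product of $A_{i,p}$'s. We use the following facts \cite{FM,C,K}.

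The monomials of $\chi_q(L(m))$ are $\le m$, and $\chi_q(L(Y_{i,p}))$ has only one dominant monomial. The module $L(Y_{i_1,p_1})\otimes\dots\otimes L(Y_{i_n,p_n})$ is generated by its highest weight vector if $p_1\ge\dots\ge p_n$, and it is simple if all $p_k$ are equal. If the $V_k\in\cC$ are simple, then $\bigotimes_kV_k(\zeta_k)$ is simple, over any extension of $\C$, provided that $\zeta_k/\zeta_l\notin q^\Z$ for $k\ne l$.

\subsection{Baxter's variables}
Let $\Psi_{i,p}$ be the $\ell$-weight whose $i$th component is $q^{-p/2}(1-q^pz)$ and whose other components are $1$. Up to a constant, it is the highest $\ell$-weight of a positive prefundamental representation. The substitution behind the Baxter relations \cite[Theorem 4.8]{FH} is $Y_{i,p}=\Psi_{i,p-d_i}/\Psi_{i,p+d_i}$. Thus the exponent of $\Psi_{i,p}$ in a monomial $m=\prod Y_{i,p}^{\mu_{i,p}}$ is
$$
\psi_{i,p}(m)=\mu_{i,p+d_i}-\mu_{i,p-d_i}.
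$$

\subsection{Quantum Grothendieck ring}\label{qgr}
We recall the construction of \cite{H1}, with the conventions of \cite[Section 2]{FQ}. The quantum torus is the free $\Z[t^{\pm1/2}]$-module on the monomials, with product $m*m'=t^{\gamma(m,m')/2}mm'$. Here $\gamma$ is the skew-symmetric bimultiplicative form with
$$
\gamma(Y_{i,p+k},Y_{j,p})=\tilde c_{ij}(k-d_i)-\tilde c_{ij}(k+d_i)-\tilde c_{ij}(-k-d_i)+\tilde c_{ij}(-k+d_i).
$$
It satisfies
\begin{equation}\label{gamma}
\gamma(A_{i,p}^{-1},m)=2\psi_{i,p}(m).
\end{equation}
The bar anti-involution inverts $t^{1/2}$ and fixes the monomials. We write $\doteq$ for equality up to a power of $t^{1/2}$.

Let $\cK_{i,t}$ be the subalgebra generated by the $Y_{i,p}(1+A_{i,p+d_i}^{-1})$ and the $Y_{j,p}^{\pm1}$, $j\ne i$. Put $\cK_t=\bigcap_i\cK_{i,t}$. This ring has a unique element $F_t(Y_{i,p})$ equal to $Y_{i,p}$ plus a combination of non-dominant monomials. For $m=\prod_kY_{i_k,p_k}$ with $p_1\ge\dots\ge p_n$, let
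$$
E_t(m)\doteq F_t(Y_{i_1,p_1})*\dots*F_t(Y_{i_n,p_n})
$$
be normalized so that $m$ has coefficient $1$. Then $\chi_{q,t}(L(m))$ is the unique bar-invariant element of $E_t(m)+\sum_{m'<m}t^{-1}\Z[t^{-1}]E_t(m')$. These elements form a basis of $\cK_t$. We extend $\chi_{q,t}$ additively to $\cC$.

\section{Quiver Hecke algebras}\label{klr}

In this section we collect the results on quiver Hecke algebras over $\C$ that will be used later.

\subsection{Definition}
Let $\Gamma$ be a quiver without loops. Its vertices are called colors, and $(\alpha_\imath,\alpha_\jmath)$ is its symmetric Cartan matrix. Let $\beta$ be a sum of $l$ simple roots, and put $P=\C[u_1,\dots,u_l]$. The algebra $R=R(\beta)$ of \cite{KL,R} acts faithfully on $\bigoplus_\nu P1_\nu$, where $\nu$ runs over the words of weight $\beta$. It is generated by the projections $1_\nu$, the \emph{dots} $u_k$, and the \emph{crossings}
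\begin{equation}\label{pol}
\tau_k(g1_\nu)=\begin{cases}(u_k-u_{k+1})^{-1}(g-g')\,1_\nu&\text{if }\nu_k=\nu_{k+1},\\
(u_k-u_{k+1})^{\#\{\nu_{k+1}\to\nu_k\}}\,g'\,1_{\nu'}&\text{otherwise.}\end{cases}
\end{equation}
Here the prime exchanges the indices $k$ and $k+1$. The grading is given by $\deg u_k=2$ and $\deg\tau_k1_\nu=-(\alpha_{\nu_k},\alpha_{\nu_{k+1}})$. We think of the letters as strands. Choose for each permutation a diagram in which two strands cross at most once. For any such choice, these diagrams form a $P$-basis of $R1_\nu$ \cite{KL}.

We put $\dim_tX=\sum_kt^{-k}\dim X^k$, and $\langle k\rangle$ raises degrees by $k$. A graded simple module is finite-dimensional and remains simple without the grading. It has a unique self-dual shift $S$, and then each $\dim_t1_\nu S$ is bar-invariant.

The convolution $M\circ M'$ is the module induced from $M\boxtimes M'$. It is the direct sum of the spaces $\tau_w(M\boxtimes M')$, where $w$ runs over the shuffles. If $\xi$ is a variable of degree $2$, we denote by $M^{\xi}$ the module $M[\xi]$ with $\xi$ added to every dot. Convolutions of such modules are taken over the ring of parameters.

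\subsection{Geometric realization}\label{geom}
Let $E_\beta$ be the space of representations of $\Gamma$ of dimension $\beta$, with the action of the base change group $G_\beta$. Let $\cL_\beta$ be the sum over $\nu$ of Lusztig's complexes \cite[Chapter 9]{L}. These are the direct images of the constant perverse sheaves on the smooth varieties of representations equipped with a flag of type $\nu$. By \cite{VV2,R},
$$
R(\beta)\simeq\Ext^\bullet_{G_\beta}(\cL_\beta,\cL_\beta),
$$
compatibly with induction. The dots are the equivariant Chern classes of the tautological line bundles. The crossings are fundamental classes, up to sign.

The simple perverse summands $\cP$ of shifts of $\cL_\beta$ are self-dual. They correspond bijectively to the self-dual simple modules, by $S=\bigoplus_k\Hom(\cP,\pH^k\cL_\beta)$. The projective cover of $S$ is $P(S)=\Ext^\bullet_{G_\beta}(\cP,\cL_\beta)$.

It follows that $R$ is graded Morita equivalent to a non-negatively graded algebra whose degree zero part is semisimple. Hence a graded module $N$ has a \emph{weight filtration} by submodules $W^kN$, determined by
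$$
\Hom_R(P(S),W^kN)=\Hom_R(P(S),N)^{\ge k}.
$$
The quotient $W^kN/W^{k+1}N$ is a direct sum of modules $S\langle k\rangle$ with $S$ self-dual and simple.

\section{Jantzen filtrations and $(q,t)$-characters}\label{jantzen}

This section contains the statement of the main result (Theorem \ref{main}). We deduce from it the conjecture of Fujita and Hernandez (Corollary \ref{conj}) and a description of the singularities of $R$-matrices (Corollary \ref{poles}).

\subsection{The filtration}
Let $V_k=L(m_k)$, $1\le k\le n$, be simple objects of $\cC$, and let $c_1\ge\dots\ge c_n$ be integers. We assume that for each $c$ the tensor product of the $V_k$ with $c_k=c$ is simple. This is automatic if the $c_k$ are distinct.

Put $\tilde V_k=V_k(e^{c_k\xi})$, a module over $\C[[\xi]]$. For $\sigma\in\Sy_n$, set
$$
\tilde V_\sigma=\tilde V_{\sigma(1)}\otimes\dots\otimes\tilde V_{\sigma(n)},\qquad V_\sigma=\tilde V_\sigma/\xi\tilde V_\sigma .
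$$
Over $\C((\xi))$ the $\tilde V_\sigma$ are simple and have the same highest $\ell$-weight. We identify them by the isomorphisms which match the products of highest weight vectors; these are products of normalized $R$-matrices. So the $\tilde V_\sigma$ are lattices in one space. Let $\tilde V_+$ and $\tilde V_-$ be the lattices for the orders $1,\dots,n$ and $n,\dots,1$.

\begin{defi}[after \cite{FuH}]
The submodule $J^kV_\sigma$ is the image in $V_\sigma$ of
\begin{equation}\label{J}
\tilde V_\sigma\cap\sum_{l\in\Z}\bigl(\xi^l\tilde V_+\cap\xi^{k-l}\tilde V_-\bigr).
\end{equation}
We put $\Gr_kV_\sigma=J^kV_\sigma/J^{k+1}V_\sigma$.
\end{defi}

The highest weight vector lies in the layer $k=0$.

\begin{thm}\label{main}
For every $\g$ and every $\sigma$, the modules $\Gr_kV_\sigma$ are semisimple, and
$$
\chi_{q,t}(V_{\sigma(1)})*\dots*\chi_{q,t}(V_{\sigma(n)})=t^{\gamma_\sigma}\sum_{k\in\Z}t^{-k}\chi_{q,t}(\Gr_kV_\sigma),
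$$
where $\gamma_\sigma=\frac12\sum_{k<l}\gamma(m_{\sigma(k)},m_{\sigma(l)})$.
\end{thm}

The proof occupies Sections \ref{lefschetz}--\ref{end}. We first give the applications.

\subsection{Proof of the conjecture of Fujita and Hernandez}
Let $\epsilon$ be a finite sequence in $I\times\Z$. Let $M(\epsilon)$ be the corresponding product of fundamental representations, and $m_\epsilon$ its highest monomial. Give the factor $L(Y_{i,p})$ the exponent $c=p$, which is allowed by Section \ref{fd}. Then $\tilde V_+$ and $\tilde V_-$ are the deformed standard and costandard modules, and \eqref{J} is the monoidal Jantzen filtration of \cite{FuH}. Put
$$
[M(\epsilon)]_t=\sum_kt^{-k}[\Gr_kM(\epsilon)]\in K(\cC)[t^{\pm1/2}].
$$
Up to the choice between $t$ and $t^{-1}$, the following is the conjecture of \cite{FuH} in its strong form.

\begin{cor}\label{conj}
For every $\g$ there is a unique $\Z[t^{\pm1/2}]$-bilinear product on $K(\cC)[t^{\pm1/2}]$ such that, for all sequences $\epsilon,\epsilon'$,
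$$
[M(\epsilon)]_t*[M(\epsilon')]_t=t^{\gamma(m_\epsilon,m_{\epsilon'})/2}[M(\epsilon)\otimes M(\epsilon')]_t .
$$
It is associative, and $[L]\mapsto\chi_{q,t}(L)$ is a ring isomorphism onto $\cK_t$. Reversing $\epsilon$ replaces $t$ by $t^{-1}$ in $[M(\epsilon)]_t$.
\end{cor}

\begin{proof}
Transport the product of $\cK_t$ along the linear isomorphism $\chi_{q,t}$. The formula then follows from Theorem \ref{main}. The $[M(\epsilon)]_t$ span by unitriangularity, which gives uniqueness. For the last assertion, apply the bar anti-involution.
\end{proof}

\subsection{Zeros and poles of $R$-matrices}

\begin{cor}\label{poles}
Let $V=L(m)$ and $W=L(m')$ be any simple objects of $\cC$, and write
$$
t^{-\gamma(m,m')/2}\chi_{q,t}(V)*\chi_{q,t}(W)=\sum_{L,k}n_{L,k}\,t^{-k}\chi_{q,t}(L),
$$
with $L$ simple. Then $\xi^k$ occurs exactly $\sum_Ln_{L,k}\dim L$ times in the Smith normal form of $R(e^\xi)$. In particular, the order of the pole of $R(\zeta)$ at $\zeta=1$ is the largest $d$ such that some $n_{L,-d}$ is non-zero. The image of the leading coefficient of $R(\zeta)$ is the semisimple module $\bigoplus_LL^{\oplus n_{L,-d}}$.
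\end{cor}

\begin{proof}
Take $(c_1,c_2)=(1,0)$. Choose a basis $(v_j)$ of $\tilde V_+$ such that $(\xi^{-k_j}v_j)$ is a basis of $\tilde V_-$. In these bases $R(e^\xi)$ is diagonal with entries $\xi^{k_j}$, and $J^k(V\otimes W)$ is spanned by the $v_j$ with $k_j\ge k$. Now apply Theorem \ref{main}.
\end{proof}

\begin{example}
For $\g=sl_2$, take $V=L(Y_2)$ and $W=L(Y_0Y_4)$. By \eqref{gamma}, the normalized product is
$$
t\,\chi_{q,t}(L(Y_0))+\chi_{q,t}(L(Y_0Y_2Y_4))+t^{-1}\chi_{q,t}(L(Y_4)).
$$
So the Smith form has entries $\xi^{-1},1,\xi$ with multiplicities $2,4,2$. Neither of the lattices $\tilde V_\pm$ contains the other, in contrast with the case of a standard module.
\end{example}

\subsection{Plan of the proof of Theorem \ref{main}}
We first show that, for simple modules over a quiver Hecke algebra, the sum in \eqref{J} is the weight filtration. We then realize all the lattices $\tilde V_\sigma$ as images of convolution products under an exact functor. This makes them graded, and the theorem becomes a computation of graded characters.

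\section{A hard Lefschetz theorem for convolution products}\label{lefschetz}

\subsection{The statement}
Let $\Gamma$ be any quiver without loops.

\begin{thm}\label{HL}
Let $S_1,\dots,S_n$ be graded simple modules, and let $c_1>\dots>c_n$ be integers. Put
$$
N_+=S_1^{c_1\xi}\circ\dots\circ S_n^{c_n\xi},\qquad N_-=S_n^{c_n\xi}\circ\dots\circ S_1^{c_1\xi}.
$$
After suitable degree shifts, $N_+$ and $N_-$ are graded $\C[\xi]$-lattices in one graded $R[\xi^{\pm1}]$-module $N$, and for all $k$
$$
\sum_{l\in\Z}\bigl(\xi^lN_+\cap\xi^{k-l}N_-\bigr)=W^kN .
$$
\end{thm}

\subsection{Hyperbolic localization}
Let $T=\C^\times$ act linearly on a vector space $E=E_-\oplus E_0\oplus E_+$, decomposed according to the sign of the weights. We write $H^\bullet_T(\mathrm{pt})=\C[\xi]$. Put
$$
Z_\pm=E_0\oplus E_\pm,\qquad O_\pm=E\setminus Z_\pm,\qquad Q=\operatorname{Spec}\C[E]^T .
$$
Then $E_0$ is closed in $Q$, and its complement is $(O_+\cap O_-)/T$. The geometric quotients $O_\pm/T$ are projective over $Q$. On each of them a non-zero multiple of $\xi$ is a relatively ample class.

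Let $\cP$ be a $T$-equivariant perverse sheaf on $E$. We assume that it is a summand of a shift of $f_*\C_X$, where $X$ is smooth and $f:X\to E$ is projective and equivariant. For a locally closed $T$-stable subset $\iota:Z\to E$, let $\pi_Z:[Z/T]\to Q$ be the natural map from the quotient stack, and set
$$
H^k(Z)=\pH^k(\pi_{Z*}\iota^!\cP).
$$
Thus $H(Z)$ is a graded object of the abelian category of perverse sheaves on $Q$, with an action of $\xi$. If $Z'$ is closed in $Z$, there is a long exact sequence
\begin{equation}\label{les}
\cdots\to H^{k-1}(Z\setminus Z')\to H^k(Z')\to H^k(Z)\to H^k(Z\setminus Z')\to\cdots
\end{equation}
If $Z\cap E_0=\emptyset$, the stabilizers are finite and $H(Z)$ is bounded. Hence the maps $H(E_0)\to H(Z_\pm)\to H(E)$ become isomorphisms once $\xi$ is inverted. Let $\Lambda$ be the common localization, and let $\Lambda_\pm\subset\Lambda$ be the image of $H(Z_\pm)$. These three objects are supported on $E_0$.

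\begin{prop}\label{hyp}
For every $k\in\Z$, the intersection $\Lambda_+\cap\xi^k\Lambda_-$ vanishes in degree $k-1$.
\end{prop}

\begin{proof}
We use four facts.

(a) \emph{$H^d(E_0)=0$ for $d<0$.} Indeed, $\iota^!$ is left $t$-exact and $H_T^\bullet(\mathrm{pt})$ lies in non-negative degrees.

(b) \emph{$\xi^k:H^{-1-k}(O_+)\to H^{-1+k}(O_+)$ is an isomorphism for $k\geq0$.} Locally, $[O_+/T]$ is the quotient of a slice by a finite group. So the direct image of $\cP$ on $O_+/T$ is $\bar\cP[1]$ with $\bar\cP$ perverse. It is a summand of a shifted direct image of the constant sheaf on the rationally smooth variety $f^{-1}(O_+)/T$. Hence $\bar\cP$ is semisimple of geometric origin, and (b) is the relative hard Lefschetz theorem \cite[6.2.10]{BBD}.

(c) \emph{$H^d(O_+\cap O_-)=0$ for $d<-1$.} The complex in question is the direct image of $\bar\cP[1]$ under the open embedding $Q\setminus E_0\to Q$, and this functor is left $t$-exact.

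(d) \emph{$\xi:H^d(E)\to H^{d+2}(E)$ is injective for $d\ge0$.} By the Gysin sequence, its kernel is a quotient of $\pH^{d+1}(\pi_*\cP)$, where $\pi:E\to Q$ and the equivariance is forgotten. This vanishes by Artin's theorem \cite[4.1.1]{BBD}, because $\pi$ is affine.

Suppose first that $k\ge1$. We chase diagrams with elements, as one may in any abelian category. Let $v\in H^{-1-k}(Z_-)$ and $v'\in H^{k-1}(Z_+)$ satisfy $\xi^kv=v'$ in $\Lambda$. By (d), this equality holds already in $H^{k-1}(E)$. The image of $v'$ in $H(O_+)$ is zero, so by (b) the image of $v$ in $H(O_+)$ is zero too. But the map $H^d(Z_-)\to H^d(O_+)$ is the composition
$$
H^d(Z_-)\to H^d(Z_-\setminus E_0)\to H^d(O_+).
$$
By \eqref{les}, the two kernels are quotients of $H^d(E_0)$ and of $H^{d-1}(O_+\cap O_-)$. For $d=-1-k$ they vanish by (a) and (c). Hence $v=0$.

For general $k$, replace $E$ by $E\oplus\C$, where $\C$ has weight $-1$, and replace $\cP$ by $\cP\boxtimes\C[1]$. This raises the degrees in $H(E_0)$ and $H(Z_+)$ by one. It lowers those in $H(Z_-)$ by one, and it multiplies the map $H(E_0)\to H(Z_-)$ by the Euler class $\pm\xi$. So the pair $(\Lambda_+,\Lambda_-)$ becomes $(\Lambda_+,\xi^{-1}\Lambda_-)\langle1\rangle$. The assertion for $E$ and $k$ is therefore the assertion for $E\oplus\C$ and $k+1$. Repeating this, we reach the case $k\ge1$.
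\end{proof}

\subsection{Proof of Theorem \ref{HL}}
We may assume that $S_k$ is self-dual, of weight $\beta_k$. Put $\beta=\sum\beta_k$. Split a graded vector space of dimension $\beta$ into summands of dimensions $\beta_k$, and let $T$ act on the $k$th summand with weight $c_k$. For $E=E_\beta$ we get $E_0=\prod E_{\beta_k}$, and $Z_\pm$ are the two spaces of block triangular representations. Put
$$
G'=\prod G_{\beta_k},\qquad R'=\bigotimes R(\beta_k),\qquad\cL'=\boxtimes_k\,\cL_{\beta_k},
$$
and let $\cS$ be the perverse sheaf on $E_0$ which corresponds to $\boxtimes_kS_k$. For a $G'$-equivariant complex $\mathcal M$ on $E_0$, set
$$
h(\mathcal M)=\bigoplus_d\Hom\bigl(\cS,\pH^d(\pi_{E_0*}\mathcal M)\bigr).
$$

The group $T$ acts trivially on the varieties which define $\cL'$. It acts with weight $c_k$ on the tautological line bundles of the $k$th factor. By the description of the generators in Section \ref{geom}, we obtain $h(\cL')=\boxtimes_kS_k^{c_k\xi}$, for the appropriate sign of $\xi$.

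Let $\Theta_\pm=p_{\pm*}\iota_\pm^!$, where $\iota_\pm:Z_\pm\to E$ is the inclusion and $p_\pm:Z_\pm\to E_0$ is the projection. Up to shifts, these functors are right adjoint to induction in the two opposite orders. The complexes $\Theta_\pm\cL_\beta$ are sums of shifts of summands of $\cL'$ \cite[9.2]{L}. This holds equivariantly as well, since the connecting maps of Lusztig's filtration vanish by parity. Therefore
$$
h(\Theta_\pm\cL_\beta)=\Ext^\bullet_{G'}(\cL',\Theta_\pm\cL_\beta)\otimes_{R'}h(\cL').
$$
By adjunction, the first factor is a shift of the $(R,R')$-bimodule which defines the convolution in the corresponding order. So the modules $h(\Theta_\pm\cL_\beta)$ are shifts of $N_+$ and $N_-$. The theorem is symmetric in the two signs, so we may label them accordingly. They are lattices in $N=h(\iota_0^!\cL_\beta)[\xi^{-1}]$, where $\iota_0:E_0\to E$.

Let $S$ be a self-dual simple $R$-module and $\cP$ its perverse sheaf. The exact functor $\Hom_R(P(S),-)$ takes $N_\pm\subset N$ to $\Hom(\cS,\Lambda_\pm)\subset\Hom(\cS,\Lambda)$. Two graded $\C[\xi]$-lattices split simultaneously into graded summands of rank one. In the $j$th summand, let $a_j$ and $b_j$ be the degrees of the generators of the $+$ and $-$ lattices. Then $a_j\equiv b_j\pmod2$.

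If $a_j+b_j\le-2$, the generator of degree $a_j$ contradicts Proposition \ref{hyp} with $k=a_j+1$. So $a_j+b_j\ge0$ for all $j$. On the other hand, the $a_j$ and the $b_j$ are the perverse degrees in which $\cS$ occurs in $\Theta_+\cP$ and in $\Theta_-\cP$. These two complexes are Verdier dual by Braden's theorem \cite{Br}, and $\cS$ is self-dual. Hence $\sum_j(a_j+b_j)=0$, and so $b_j=-a_j$ for every $j$.

In the $j$th summand, the intersection $\xi^lN_+\cap\xi^{k-l}N_-$ gives the part of degree at least $\max(a_j+2l,\,2k-a_j-2l)$. The sum over $l$ is the part of degree at least $k$. As this holds for all $S$, the theorem follows.\qed

\begin{cor}\label{words}
The associativity conjecture of \cite{FuH} holds for symmetric quiver Hecke algebras over $\C$ and every reduced word. More precisely, the monoidal Jantzen filtration of any product of the cuspidal modules of that word is its weight filtration, up to a shift.
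\end{cor}

\begin{proof}
The cuspidal modules are real \cite{KKKO2}, so their powers are simple. Apply Theorem \ref{HL} to these powers. The dots of different factors have different eigenvalues, so by Frobenius reciprocity an isomorphism between the generic fibers is unique up to a scalar. The $R$-matrices of \cite{KKK} are homogeneous. Hence they embed the deformed product, in any order, as a graded lattice $N'\subset N$. The image of $N'\cap W^kN$ in $N'/\xi N'$ is $W^k(N'/\xi N')$. So the class defined by the filtration is the normalized class in the graded Grothendieck ring, and this ring is associative.
\end{proof}

\section{Baxter's variables and quiver Hecke algebras}\label{functor}

In this section we attach a quiver to $\g$ and construct an exact functor $\F$ with values in $\cC$. We show that it takes simple modules to simple modules or zero (Proposition \ref{simple}), and that every simple object of $\cC$ is obtained in this way (Corollary \ref{all}).

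\subsection{Slots and configurations}
A \emph{black slot} is a pair $s=(i,p)\in I\times\Z$. Its position is $p$, and its color is $(i,\,p\bmod2d_i)$. Orient the Dynkin diagram of $\g$. Draw an arrow from the color of $(i,p)$ to the color of $(j,p')$ if $i\to j$ and
$$
p-p'\equiv d\pmod{2d},\qquad d=\min(d_i,d_j).
$$
The resulting graph consists of two copies of a simply-laced Dynkin diagram. For $\g$ of type $B_l$, $C_l$, $F_4$, $G_2$, this diagram is $A_{2l-1}$, $D_{l+1}$, $E_6$, $D_4$.

For each $(i,p)$ we add a supply of \emph{red} vertices of type $(i,p)$. Each of them has one arrow, which goes to the color of $(i,p+d_i)$, and has its own slot at position $p$. This defines $\Gamma$. We order all slots by position, breaking ties in a fixed way. Slots with the same position have orthogonal colors. We write $\alpha_s$ for the simple root of the color of $s$.

Given $(i,p)$, put $s^\pm=(i,p\pm d_i)$. These are consecutive slots of one color. Let $G_{i,p}$ be the set of slots between them whose color is joined to theirs. It consists of the red slots of type $(i,p)$ and of the $(j,p')$ such that $Y_{j,p'}^{-1}$ occurs in $A_{i,p}$. Write $G_{i,p}=G^+\sqcup G^-$, where $s\in G^+$ if the arrow starts at the color of $s$.

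We only consider weights $\beta$ which contain each red root at most once and are orthogonal to all black roots. The factors of a convolution will always have no red vertex in common. A \emph{configuration} is a family $a=(a_s)$ of non-negative integers with $\sum a_s\alpha_s=\beta$. Reading its strands from left to right gives a word $\nu_a$. For a black slot $s$, put
\begin{equation}\label{mu}
\mu_s(a)=-a_s-\sum_{s'<s}(\alpha_s,\alpha_{s'})a_{s'},\qquad m(a)=\prod_sY_s^{\mu_s(a)}.
\end{equation}
The product is finite, and for fixed $\beta$ it determines $a$. In Baxter's variables the formula becomes local:
\begin{equation}\label{psi}
\psi_{i,p}(m(a))=\mu_{s^+}(a)-\mu_{s^-}(a)=\sum_{s\in G_{i,p}}a_s-a_{s^-}-a_{s^+}.
\end{equation}
Moving one strand from $s^+$ to $s^-$ multiplies $m(a)$ by $A_{i,p}^{-1}$.

\subsection{The functor}
The dots and the crossings inside the slots of $a$ generate a nil-Hecke algebra. It contains $\Sy_a=\prod_s\Sy_{a_s}$, and it is a matrix algebra over $P_a=P^{\Sy_a}$. Let $1_a$ be the symmetrizer of $\Sy_a$. For an $R(\beta)$-module $M$, put
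$$
\F_a(M)=1_aM\Bigl\langle\sum_s\tbinom{a_s}{2}\Bigr\rangle,\qquad\F(M)=\bigoplus_a\F_a(M).
$$
Then $\dim_t1_{\nu_a}M=\prod_s[a_s]_t!\cdot\dim_t\F_a(M)$. We call $M$ \emph{bounded} if $\F_a(M)=0$ for almost all $a$.

Elements of $1_bR1_a$ are determined by the maps $P_a\to P_b$ which they induce. Let $b$ be obtained from $a$ by moving a strand with dot $u$ from $s^+$ to $s^-$, and let $g\in P_a[u]$. Multiply by $g$, and then carry this strand from the left end of $s^+$ to the left end of $s^-$. Up to sign, this gives the element $f_{i,p}(g)\in1_bR1_a$ which acts by
\begin{equation}\label{move}
f_{i,p}(g):\ g_1\longmapsto\sum_{u\in s^-}g\,g_1\,\frac{\prod_{u'\in G^-}(u-u')}{\prod_{u'\in s^-,\,u'\ne u}(u-u')}.
\end{equation}
The sum and the products run over the dots of $b$ in the indicated slots. In each term, $u$ enters $g_1$ as a variable of the slot $s^+$. Exchanging $+$ and $-$ defines the opposite move $e_{i,p}(g)$. Counting crossings and using \eqref{psi}, we find that on $\F_a(M)$
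\begin{equation}\label{deg}
\deg f_{i,p}(g)=\deg g+1+\psi_{i,p}(m(a)).
\end{equation}
Let $\pi_{s,k}$ be the sum of the $k$th powers of the dots in the slot $s$. Then
\begin{equation}\label{comm}
[\pi_{s^\mp,k},f_{i,p}(g)]=\pm f_{i,p}(u^kg),\qquad f_{i,p}(g)g'=f_{i,p}(gg')\quad(g'\in P_a),
\end{equation}
and the other $\pi_{s,k}$ commute with $f_{i,p}(g)$. Similar relations hold for $e_{i,p}(g)$. We refer to the elements of the $P_a$ and to the moves as the \emph{elementary operators}.

\subsection{Action of the quantum loop algebra}
We use the difference operators of \cite{GKLO} and \cite[Theorem 7.1]{FT}, which are also recalled in \cite[Section 2]{T}. Take a variable $w_{i,k}$ for each black strand over $i$, and a central variable for each red strand. Let $Z_i(z)=\prod(1-w/z)$ be the product over the red variables with type in $\{i\}\times\Z$. Put
$$
W_i(z)=\prod_k(1-w_{i,k}/z),\qquad W_{ji}(z)=\prod_{l=1}^{-c_{ji}}W_j(q_j^{-c_{ji}-2l}z)\quad(j\ne i).
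$$
Let $D_{i,k}$ be the shift $w_{i,k}^{1/2}\mapsto q_iw_{i,k}^{1/2}$. The following operators satisfy the relations of $U$:
\begin{equation}\label{gklo}
\begin{aligned}
x^+_{i,r}&=\kappa_i^+\sum_kw_{i,k}^r\,\frac{Z_i(w_{i,k})\prod_{j\to i}W_{ji}(w_{i,k})}{\prod_{l\ne k}(1-w_{i,l}/w_{i,k})}\,D_{i,k}^{-1},\\
x^-_{i,r}&=\kappa_i^-\sum_k(q_i^2w_{i,k})^r\,\frac{\prod_{j\leftarrow i}W_{ji}(q_i^2w_{i,k})}{\prod_{l\ne k}(1-w_{i,l}/w_{i,k})}\,D_{i,k},\\
\phi_i^\pm(z^{-1})&=\kappa_i\,\frac{Z_i(z)\prod_{j\ne i}W_{ji}(z)}{W_i(z)W_i(q_i^{-2}z)}.
\end{aligned}
\end{equation}
The shift in \cite{FT} is zero here, because $\beta$ is orthogonal to the black roots. We have divided $x^+_{i,r}$ and $\phi_i^\pm$ by the square root of the central element $\phi^+_{i,0}\phi^-_{i,0}$. We need only two properties of the prefactors. Each is a fixed constant times a symmetric monomial in the square roots of the variables, with one factor for each strand. The effect of $\kappa_i$ is to replace every factor $1-w/z$ of $\phi_i^\pm$ by $w^{-1/2}(1-w/z)$.

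To a strand with dot $u$ we assign the value $q^{p-d_i}e^u$ if it lies in the black slot $(i,p)$, and the value $q^pe^u$ if it is red of type $(i,p)$. The completions of the $P_a$ then become the rings of formal germs of symmetric functions at the points given by the configurations. The factors of $x^\pm_{i,r}$ which vanish at such a point correspond exactly to the linear factors in \eqref{move}. So on these germs
\begin{equation}\label{action}
x^+_{i,r}=\sum_pe_{i,p}(q^{pr}e^{ru}\eta^+),\qquad x^-_{i,r}=\sum_pf_{i,p}(q^{pr}e^{ru}\eta^-).
\end{equation}
Here the $\eta^\pm$ are invertible power series, which depend on $a,i,p$ but not on $r$.

By faithfulness of \eqref{pol}, the relations of $U$ hold among these elements of the completed spaces $1_bR1_a$. Hence $U$ acts on $\F(M)$ whenever $M$ is finite-dimensional, graded and bounded. It also acts on the completions of the deformations of such modules. By \eqref{psi} and \eqref{gklo}, $\F_a(M)$ is the $\ell$-weight space of $\ell$-weight $m(a)$. So $\F$ is an exact functor to $\cC$.

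\begin{rem}
Let $T_i(z)$ be the Cartan series of \cite{FH}, which is polynomial up to a scalar series by \cite[Theorem 5.17]{FH}. If the red dots act by zero, then $\prod_k(1-z/w_{i,k})$ equals $T_i(zq_i^2)/T_i(z)$, again up to a scalar series. The next lemma recovers the dots from this polynomial, and with them the grading.
\end{rem}

\begin{lem}\label{image}
Let $M$ be finite-dimensional, graded and bounded, and let $J\subset I$. On $\F(M)$, the algebra generated by $U_J$, $U^0$ and the red dots equals the algebra generated by the $P_a$ and the moves $e_{j,p}(g)$, $f_{j,p}(g)$ with $j\in J$.
\end{lem}

\begin{proof}
Call the first algebra $\mathcal A$. It is contained in the second by \eqref{action}. It contains the projections onto the $\F_a(M)$, since the $m(a)$ are distinct. For $r>0$, the operator $-r(q_i-q_i^{-1})h_{i,r}$ acts by
$$
\sum_{p,k}q^{pr}\frac{r^k}{k!}\Bigl(\sum_{s\in G_{i,p}}\pi_{s,k}-\pi_{s^-,k}-\pi_{s^+,k}\Bigr).
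$$
This sum is finite, and the functions $r\mapsto q^{pr}r^k$ are linearly independent. So each expression in parentheses lies in $\mathcal A$. By induction on the position, so does each $\pi_{s,k}$, and hence so does $P_a$. Now \eqref{comm} shows that the series $g$ with $f_{i,p}(g)\in\mathcal A$ form an ideal. This ideal contains the unit $\eta^-$. The same argument applies to $e_{i,p}$.
\end{proof}

\subsection{Simple modules}

\begin{prop}\label{simple}
If $S$ is bounded and simple, then $\F(S)$ is simple or zero.
\end{prop}

\begin{proof}
The red dots are central and nilpotent, so they act by zero. Let $X=\bigoplus X_a$ be a non-zero submodule of $\F(S)$. By Lemma \ref{image} it is stable under the elementary operators. The space $PX_a\subset1_{\nu_a}S$ is stable under the dots and under the crossings inside slots, and $1_aPX_a=X_a$.

Let $\tau$ be a diagram which carries an extreme strand of a slot to the near end of the neighboring slot of its color, changing $a$ into $b$. It crosses only other colors, so $\tau P=P\tau$. Let $\partial:P\to P_b$ be the longest divided difference operator, and let $g_l$, $g'_l$ be bases of $P$ over $P_b$ which are dual with respect to $\partial$. Then $\tau1_a=\sum_lg_l\,\partial g'_l\tau1_a$, and each $\partial g_l'\tau1_a$ is a move. Hence $\tau PX_a\subset PX_b$.

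Now let $a,b$ be arbitrary, and fix a color-preserving bijection between their strands. View the slots as disjoint real intervals. Give the black strands generic initial and final points in them, and keep the red strands fixed. Move the black strands to their final points one at a time. Start with those going to the right, in decreasing order of their initial points. Continue with those going to the left, in increasing order. Then two strands cross at most once. The resulting diagram is a product of diagrams $\tau$ and of crossings inside slots. Such diagrams form a $P$-basis of $1_{\nu_b}R1_{\nu_a}$. Taking $X_a\ne0$, we get $PX_b\supset1_{\nu_b}RX_a=1_{\nu_b}S$. So $X_b=\F_b(S)$.
\end{proof}

The use of \eqref{inverse} in the next lemma is borrowed from \cite{HZ}.

\begin{lem}\label{fund}
For each $(i,p)$ there is a bounded self-dual simple module $K_{i,p}$ with $\F(K_{i,p})\simeq L(Y_{i,p})$.
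\end{lem}

\begin{proof}
Put $p'=p+d_i$. Consider red strands $\rho,\rho'$ of types $(i,p')$ and $(i^*,p'+r^\vee h^\vee)$, and let $\imath,\jmath$ be the black colors joined to them. For $0<k<r^\vee h^\vee$, place $\tilde c_{ij}(k)$ black strands in the slot $(j,p'+k)$. Call this configuration $a$. By \eqref{inverse}, the right side of \eqref{psi} vanishes identically. So $\mu_s(a)=0$ for all $s$. In particular the weight of $a$ is orthogonal to the black roots.

Consider the Lie algebra of the black graph and its fundamental module $V(\varpi_\imath)$. Put $\lambda_s=\varpi_\imath-\sum a_{s'}\alpha_{s'}$, where the sum runs over the black slots $s'<s$. For $s$ between $\rho$ and $\rho'$, the equation $\mu_s(a)=0$ says that $(\alpha_s,\lambda_s)=a_s\ge0$. So the $\lambda_s$ are extremal weights. The equations for large $s$ say that the last of them is $-\varpi_\jmath$. Thus the lowering operators given by the black part $\nu$ of $\nu_a$ take the highest vector of $V(\varpi_\imath)$ to a non-zero lowest vector.

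By the cyclotomic categorification theorem \cite{KK}, there is a self-dual simple module $D$ with $1_\nu D\ne0$, all of whose words have this property. These words begin with exactly one letter $\imath$ and end with exactly one letter $\jmath$. So the first and last crossings act by zero on $D$. The first and last dots therefore commute with all generators on $D$, and they act by zero too.

Add to each word a red letter of type $(i,p-d_i)$ on the left, and $\rho'$ on the right. Let the new dots and crossings act by zero. The defining relations of \cite{KL,R} are satisfied, because the extreme black dots vanish and each red color occurs once. We obtain a bounded simple module $K_{i,p}$.

The configuration $a$, with its new left red strand, has monomial $\Psi_{i,p-d_i}/\Psi_{i,p+d_i}=Y_{i,p}$. Move one of its strands to the right, into a slot $s$. Then either it has passed $\rho'$, or $\lambda_s$ is replaced by $\lambda_s+\alpha_s$, which is not a weight of $V(\varpi_\imath)$. So all $x^+_{j,r}$ kill $\F_a(K_{i,p})\neq0$. We conclude by Proposition \ref{simple}.
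\end{proof}

\begin{example}
For the long node of $G_2$, the module $D$ has the two words $1\,0\,2\,3\,0\,1$ and $1\,0\,3\,2\,0\,1$, where $0$ is the central vertex of $D_4$. For $p=-3$ the red strands are at $-6$ and $12$. The colors $1,2,3$ have the slots $\{-3,3,9\}$, $\{-1,5,11\}$, $\{-5,1,7\}$, and the color $0$ has the even slots. There are $15$ ways to place the two words, and $15$ is the dimension of this fundamental representation.
\end{example}

\subsection{Graded characters}
For $M$ finite-dimensional, graded and bounded, put $\Phi(M)=\sum_a\dim_t\F_a(M)\,m(a)$. At $t=1$ this is $\chi_q(\F(M))$. It is bar-invariant if $M$ is self-dual and simple. Counting shuffles gives
\begin{equation}\label{shuffle}
\dim_t\F_b(M\circ M')=\sum_{a+a'=b}t^{-\delta(a,a')}\dim_t\F_a(M)\,\dim_t\F_{a'}(M'),
\end{equation}
where
$$
\delta(a,a')=-\sum_{s>s'}(\alpha_s,\alpha_{s'})a_sa'_{s'}-\sum_sa_sa'_s .
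$$
By \eqref{mu}, a move from $s^+$ to $s^-$ in $a$ changes $\delta$ by $-\psi_{i,p}(m(a'))$. The sum $\delta(a,a')+\delta(a',a)$ depends only on the weights. So the same move in $a'$ changes $\delta$ by $\psi_{i,p}(m(a))$. By \eqref{gamma}, the number $\delta(a,a')+\frac12\gamma(m(a),m(a'))$ is unchanged by all moves. Hence
\begin{equation}\label{mult}
\Phi(M\circ M')\doteq\Phi(M)*\Phi(M').
\end{equation}

\begin{cor}\label{all}
Every simple object of $\cC$ is of the form $\F(S)$, with $S$ bounded, self-dual and simple. One may choose $S$ so as to avoid any finite set of red vertices.
\end{cor}

\begin{proof}
For a dominant monomial $m$, form the convolution of the $K_{i,p}$ over the factors of $m$, using new red vertices. Take for $S$ the composition factor in which the highest monomial $m$ occurs.
\end{proof}

\section{Convolution products and tensor products}\label{products}

This section is devoted to the following result. Put $B=\C[\xi_1,\dots,\xi_n]$. Let $\hat B$ be its completion at the origin, and $\K$ the fraction field of $\hat B$.

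\begin{thm}\label{tensor}
Let $S_1,\dots,S_n$ be bounded simple modules with $V_k=\F(S_k)\ne0$. There is an isomorphism of $U\otimes\hat B$-modules
$$
\F(S_1^{\xi_1}\circ\dots\circ S_n^{\xi_n})\otimes_B\hat B\simeq V_1(e^{\xi_1})\otimes_{\hat B}\dots\otimes_{\hat B}V_n(e^{\xi_n}).
$$
\end{thm}

We argue by induction, starting from the trivial case $n=0$. Let $M$ be the convolution of the first $n-1$ factors, and put $M'=S_n^{\xi_n}$ and $N=M\circ M'$. All three are free graded $B$-modules. Let $v'$ be a highest weight vector of $V_n$, and let $a'$ be its configuration. The space $\F_{a'}(S_n)$ is one-dimensional, so $P_{a'}$ acts on $v'\in\F(M')$ by evaluating all dots at $\xi_n$.

\subsection{Separating the strands}\label{sep}
Decompose $N_\K$ into generalized eigenspaces for the dots. On such an eigenspace, call a strand \emph{primed} if its eigenvalue is $\xi_n$. The part in which all primed strands come last is $(M\boxtimes M')_\K$.

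The difference of a primed and an unprimed dot is invertible. So \eqref{pol} can be solved for the plain transposition of two such neighboring strands. These transpositions belong to the completion of $R_\K$ at the central character of $N_\K$. That completion acts faithfully on the completed polynomial representation, so identities may be checked there. Using the transpositions to move the primed strands to the right, and taking invariants, we get
\begin{equation}\label{generic}
\F_b(N)_\K=\bigoplus_{a+a''=b}\F_a(M)_\K\otimes\F_{a''}(M')_\K .
\end{equation}
The moves act on the right side by the same formula \eqref{move}. Its terms with $u$ unprimed give a move in the first factor, and those with $u$ primed give a move in the second. In each case the strands of the other kind contribute an invertible factor to $g$.

\subsection{A copy of $\F(M)$ in $\F(N)$}
Let $v\in\F_a(M)$. Let $\tau_w$ be a reduced diagram which shuffles $\nu_a\nu_{a'}$ into $\nu_{a+a'}$, keeping the strands of $a'$ on the right in each slot. We claim that $\tau_w(v\boxtimes v')$ has only the component in which the primed strands are in these positions.

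Number the strands of each color from left to right. Define the height of a component as the sum of the numbers of its primed strands. Only a crossing of equal colors changes the height, and it lowers it by at most one. For the component just described, every such crossing lowers it. So all other components of $\tau_w(v\boxtimes v')$ have greater height.

On the other hand, every configuration of $V_n$ is obtained from $a'$ by moves to the left. Consider a non-zero eigenspace of $1_{\nu_{a+a'}}N_\K$. Up to any given slot, it has at least as many primed strands of each color as $a'$ has. Its $k$th primed strand of that color is therefore no further to the right than in the described component, and its height is no greater. This proves the claim.

By \eqref{pol}, the surviving component is the transposed vector $v\boxtimes v'$ multiplied by one factor $1$, $\pm(u-u')$ or $\pm(u-u')^{-1}$ for each crossing. Now merge the two groups of strands in each slot by crossing them. We obtain a vector $y(v)\in\F_{a+a'}(N)$. In terms of \eqref{generic},
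\begin{equation}\label{y}
y(v)=\pm\Bigl(\prod_s\prod_{u\in s}(u-\xi_n)^{n_s}\Bigr)v\otimes v',
\end{equation}
where $u$ runs over the dots of $a$ and
$$
n_s=\sum_{s'<s,\ s'\to s}a'_{s'}-\sum_{s'\le s,\ \alpha_{s'}=\alpha_s}a'_{s'} .
$$
The arrow refers to the colors. Counting crossings gives
$$
\deg y(v)=\deg v+\deg v'+\delta(a,a').
$$

\begin{lem}\label{gen}
The vectors $y(v)$ generate $\F(N)\otimes_B\hat B$ over $U\otimes\hat B$.
\end{lem}

\begin{proof}
Apply all monomials in the $f_{i,p}(u^k)$ to $v'\in V_n$. By \eqref{comm}, the span of these vectors is stable under all $f_{i,p}(g)$, so it is $V_n$. Hence we can choose monomials $X_l$ in the operators $f_{i,p}((u-\xi_n)^k)$ such that the $X_lv'$ form a basis of $\F(M')$. Let $(v_j)$ be a homogeneous basis of $\F(M)$, compatible with the configurations. Consider the vectors $X_ly(v_j)\in\F(N)$.

Expand the factors contributed by the unprimed strands in powers of $u-\xi_n$. By Section \ref{sep},
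$$
X_l(v\otimes v')=\theta_l(v)\otimes X_lv'+\cdots,
$$
where $\theta_l$ is an invertible operator on $\F(M)_\K$. In the omitted terms, the second factor either has a higher weight, or has the same weight and a larger degree in $V_n$. So the $X_ly(v_j)$ are linearly independent over $\K$.

Let $v_j$ and $X_lv'$ have configurations $a$ and $a''$. By \eqref{deg}, the degree of each factor of $X_l$ on $\F(N)$ exceeds its degree on $\F(M')$ by $\psi_{i,p}(m(a))$. This is the corresponding change of $\delta$. Hence
$$
\deg X_ly(v_j)=\deg v_j+\deg X_lv'+\delta(a,a'').
$$
By \eqref{shuffle}, these are the degrees of a homogeneous $B$-basis of $\F(N)$. The transition determinant is thus a non-zero polynomial of degree zero, and the $X_ly(v_j)$ form a basis. We conclude by Lemma \ref{image}, applied modulo $(\xi_1,\dots,\xi_n)$, and by Nakayama's lemma.
\end{proof}

\subsection{Proof of Theorem \ref{tensor}}
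Apply $x^+_{i,r}$ to a vector $v\otimes v'$ in \eqref{generic}. The terms which move a primed strand vanish, since $v'$ has highest weight. The coefficients in \eqref{gklo} are products over the strands. So the remaining terms are those of $(x^+_{i,r}v)\otimes v'$, except that the move from $s^-$ to $s^+$ carries an extra factor
$$
\eta_{i,p}(u)\,(u-\xi_n)^{n_{s^+}-n_{s^-}},\qquad\eta_{i,p}\in\hat B[[u]]^\times .
$$
This factor comes from the primed strands and does not depend on $v$ or $r$. For the black slots, choose units $g_s\in\hat B[[u]]$ with $g_{s^+}/g_{s^-}=\eta_{i,p}$ for all $(i,p)$. Then the map
$$
\iota(v)=\Bigl(\prod_{s\text{ black}}\ \prod_{u\in s}g_s(u)(u-\xi_n)^{n_s}\Bigr)v\otimes v'
$$
commutes with all $x^+_{i,r}$. By \eqref{y}, its image on $\F(M)\otimes_B\hat B$ is the span of the $y(v)$.

By induction, the right side of the theorem is $X=(\F(M)\otimes_B\hat B)\otimes V_n(e^{\xi_n})$, and $X_\K$ is simple. Let $v_0$ be the highest weight vector of $\F(M)$. The module $\F(N)_\K$ has the same dimension as $X_\K$, and $\iota(v_0)$ is a highest weight vector with the same $\ell$-weight as $v_0\otimes v'\in X$. So there is an isomorphism $\varphi:X_\K\to\F(N)_\K$ with $\varphi(v_0\otimes v')=\iota(v_0)$.

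We claim that $\varphi(v\otimes v')=\iota(v)$ for all weight vectors $v$. By \eqref{coprod} and descending induction on the weight, the difference is killed by all $x^+_{i,r}$. In a simple module, such a vector vanishes unless it has the highest weight. This proves the claim.

Finally, the $v\otimes v'$ generate $X$ by \eqref{coprod}, and the $\iota(v)$ generate $\F(N)\otimes_B\hat B$ by Lemma \ref{gen}. So $\varphi$ identifies the two lattices.\qed

\section{End of the proof of Theorem \ref{main}}\label{end}

We first show that $\Phi(S)$ depends only on $\F(S)$. We then prove the theorem with these graded characters in place of $\chi_{q,t}$, and finally we identify the two.

\subsection{The graded character is intrinsic}\label{intrinsic}
Let $S$ be bounded and simple, and let $J\subset I$. By Lemma \ref{image}, the image of $U_JU^0$ on $\F(S)$ is a graded algebra. Let $L$ be a graded composition factor for this algebra. By the triangular decomposition, $L$ is a simple $U_J$-module. Shift the grading so that its highest weight vector $v$ has degree zero.

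\begin{lem}\label{rule}
The graded dimensions of the $\ell$-weight spaces of $L$ are given by a rule which involves only the $U_J$-module $L$.
\end{lem}

\begin{proof}
For $j\in J$, write $x^-_{j,r}=\sum_{p,k}q^{pr}\frac{r^k}{k!}X_{j,p,k}$ on $L$. This determines the operators $X_{j,p,k}$. On the $\ell$-weight $m$, assign to $X_{j,p,k}$ the formal degree $2k+1+\psi_{j,p}(m)$. By \eqref{action} and \eqref{deg}, this operator is a non-zero multiple of $f_{j,p}(u^k)$, which has that degree, plus terms of larger degree. By \eqref{comm}, the monomials in the $f_{j,p}(u^k)$ applied to $v$ span $L$. Descending induction on $d$ now shows that $L^{\ge d}$ is spanned by the monomials in the $X_{j,p,k}$ of formal degree at least $d$, applied to $v$.
\end{proof}

Taking $J=I$, we may define $\ell_t(L)=\Phi(S)$ for a simple $L\in\cC$, where $S$ is any bounded self-dual simple module with $\F(S)\simeq L$. This element is bar-invariant, and its highest monomial has coefficient $1$. We extend $\ell_t$ additively.

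\begin{lem}\label{Ft}
We have $\ell_t(L(Y_{j,p}))=F_t(Y_{j,p})$.
\end{lem}

\begin{proof}
The left side has non-negative coefficients and specializes to $\chi_q(L(Y_{j,p}))$. So its only dominant monomial is $Y_{j,p}$. It remains to show that it lies in $\cK_{i,t}$ for each $i$.

Section \ref{functor} applies to the algebra $U_{\{i\}}$, with $I$ replaced by $\{i\}$ and with the same $d_i$. In that case $K_{i,p}$ has a single black strand with two available slots, and $\Phi(K_{i,p})=Y_{i,p}(1+A_{i,p+d_i}^{-1})$. By \eqref{mult} and unitriangularity, the graded character of a simple $U_{\{i\}}$-module of highest monomial $\bar m$ is a linear combination of $*$-products of these binomials, with highest monomials $\le\bar m$.

Let $L$ be a graded composition factor of $\F(K_{j,p})$ for $U_{\{i\}}U^0$. Let $m$ be its highest monomial, and let $\bar m$ be the part of $m$ in the variables of index $i$. By Lemma \ref{rule}, the graded character of $L$ is obtained, up to a power of $t$, from the rank one character by the substitution $\bar m\prod A_{i,p'}^{-1}\mapsto m\prod A_{i,p'}^{-1}$. By \eqref{gamma}, $\gamma(A_{i,p'},\cdot)$ involves only the variables of index $i$. Hence the substitution takes each of the above products to the same product in $\cK_{i,t}$, multiplied by a power of $t^{1/2}$ and a monomial in the other variables. Summing over $L$ finishes the proof.
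\end{proof}

\subsection{The Jantzen filtration is the weight filtration}
Return to the setting of Theorem \ref{main}. By Corollary \ref{all}, we can write $V_k=\F(S_k)$ with self-dual $S_k$ which have no red vertex in common. Let $N_\sigma$ be the convolution of the $S_k^{c_k\xi}$ in the order $\sigma$. Specializing Theorem \ref{tensor}, we see that $\tilde V_\sigma$ is the completion of $\F(N_\sigma)$.

For each value $c$, the convolution of the $S_k$ with $c_k=c$ has exactly one composition factor which is not killed by $\F$. Its image under $\F$ is the simple tensor product of these $V_k$. Apply Theorem \ref{HL} to these composition factors and to the distinct values $c$. We obtain lattices $N_\pm\subset N$. By Theorem \ref{tensor} again, the completions of $\F(N_\pm)$ are isomorphic to $\tilde V_\pm$.

The modules $N_\sigma$ and $N_\pm$ have the same weight, and each red dot acts on all of them by the same multiple of $\xi$. Apply Lemma \ref{image} to the direct sum of two of them, modulo all powers of $\xi$. It shows that a $\C[[\xi]]$-linear map between the completions commutes with $U$ if and only if it commutes with the elementary operators. So the homogeneous components of an intertwiner are intertwiners. Since intertwiners are unique up to a scalar, they are homogeneous up to a scalar.

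It follows that each $\tilde V_\sigma$ is the completion of a graded lattice in $\F(N)$, isomorphic to a shift of $\F(N_\sigma)$. In particular $\tilde V_\pm$ is the completion of $\xi^{k_\pm}\F(N_\pm)$ for some integers $k_\pm$. Put $k_0=k_++k_-$. The functor $\F$ is exact, so by Theorem \ref{HL} the sum in \eqref{J} is the completion of $\F(W^{k+k_0}N)$. Therefore $\Gr_kV_\sigma$ is a graded subquotient of
$$
\F(W^{k+k_0}N/W^{k+k_0+1}N).
$$
This is a direct sum of modules $\F(S)\langle k+k_0\rangle$ with $S$ bounded, self-dual and simple. By Proposition \ref{simple}, $\Gr_kV_\sigma$ is semisimple, and its graded character is $t^{-k-k_0}\ell_t(\Gr_kV_\sigma)$. Summing over $k$ and using \eqref{mult}, we obtain
\begin{equation}\label{last}
\ell_t(V_{\sigma(1)})*\dots*\ell_t(V_{\sigma(n)})=t^{\gamma_\sigma}\sum_kt^{-k}\ell_t(\Gr_kV_\sigma).
\end{equation}
The power of $t$ is fixed by the highest monomial, which occurs in $\Gr_0$.

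\subsection{Comparison with the $(q,t)$-characters}
It remains to show that $\ell_t=\chi_{q,t}$. Write a dominant monomial as $m=\prod_kY_{i_k,p_k}$ with $p_1\ge\dots\ge p_n$. Take $V_k=L(Y_{i_k,p_k})$, $c_k=p_k$ and $\sigma=1$. The lattice $\tilde V_+$ is generated by its highest weight vector, so $\tilde V_+\subset\tilde V_-$. Hence $\Gr_k=0$ for $k<0$. The layer $\Gr_0$ is a non-zero semisimple quotient of a highest weight module, so it is $L(m)$. By \eqref{last} and Lemma \ref{Ft},
$$
E_t(m)\in\ell_t(L(m))+\sum_{m'<m}t^{-1}\Z[t^{-1}]\,\ell_t(L(m')).
$$
Inverting this unitriangular system gives
$$
\ell_t(L(m))\in E_t(m)+\sum_{m'<m}t^{-1}\Z[t^{-1}]E_t(m').
$$
Since $\ell_t(L(m))$ is bar-invariant, it equals $\chi_{q,t}(L(m))$. Thus \eqref{last} is the formula of Theorem \ref{main}.\qed

\end{document}
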